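\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The Donoho--Stark conjecture in every dimension,\\ for large and for small sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Among all subsets of $\R^d$ of a given large measure, balls are shown to be the only maximizers of the energy concentration of functions bandlimited to a ball. The sharp constant is the first eigenvalue of the concentration problem for the Hankel transform. For small measures we optimize over both the set and the spectrum, and the only maximizers are dual pairs of ellipsoids. In each dimension, a compact range of measures is not covered.
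\end{abstract}

\section{Introduction}

A bandlimited function on the line cannot have all its energy in an interval. The largest possible fraction is the first eigenvalue of the problem solved by the \emph{prolate spheroidal functions} \cite{SP}, and Landau derived his density conditions for sampling and interpolation from the same eigenvalue problem for general sets \cite{L}. In 1989, Donoho and Stark \cite{DS89} conjectured that, when the band is an interval, no set captures more energy than an interval of the same measure. They proved this for time--bandwidth products up to $0.8$ \cite{DS93}. The full conjecture has recently been proved by Abreu and Speckbacher \cite{AS}.

In several variables intervals are replaced by balls, and the radial part of the Fourier transform is the Hankel transform of order $\alpha=d/2-1$. The corresponding eigenfunctions were found by Slepian \cite{S} and reappear in random matrix theory \cite{TW}. Abreu and Bandeira \cite{AB} studied the Hankel eigenvalue problem for more general sets and obtained the analogue of Landau's conditions. Their trace and norm estimates say \emph{how many} functions a set can concentrate. We ask \emph{how well} a set of given measure can concentrate one function, and which sets do it best.

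We write $|E|$ for the Lebesgue measure of $E\subset\R^d$ and $B_R$ for the ball of radius $R$ about the origin. Sets which differ by a null set are identified.

\begin{definition}
Let $E,S\subset\R^d$ have finite positive measure. The \emph{concentration} of the pair $(E,S)$ is
\[
\lambda_0(E,S)=\max\Big\{\int_E|f|^2:\ \|f\|_{L^2(\R^d)}=1,\ \widehat f=0\text{ outside }S\Big\},
\]
where $\widehat f(\xi)=(2\pi)^{-d/2}\int f(x)e^{-ix\cdot\xi}dx$.
\end{definition}

The maximum exists, since it is the first eigenvalue of a compact operator. We prove two theorems.

\begin{theorem}\label{large}
For every $d\ge2$ there is $R_d$ with the following property. If $R\ge R_d$ and $E\subset\R^d$ is a measurable set with $|E|=|B_R|$, then
\begin{equation}\label{main1}
\lambda_0(E,B_1)\le\lambda_0(B_R,B_1),
\end{equation}
with equality if and only if $E$ is a ball. The inequality remains true if $B_1$ is replaced, on the left, by any spectrum of diameter at most $2$.
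\end{theorem}

\begin{theorem}\label{small}
For every $d\ge1$ there is $r_d>0$ with the following property. If $0<R\le r_d$ and $E,S\subset\R^d$ are measurable sets with $|E||S|=|B_R||B_1|$, then
\begin{equation}\label{main2}
\lambda_0(E,S)\le\lambda_0(B_R,B_1),
\end{equation}
with equality if and only if $E$ and $S$ are translates of $TB_R$ and $(T^{\top})^{-1}B_1$ for an invertible matrix $T$.
\end{theorem}

Thus the $d$-dimensional Donoho--Stark inequality (\ref{main1}) holds for every $R$ outside $(r_d,R_d)$. We do not prove it inside this interval, and we have not computed the two thresholds.

The main difficulty in Theorem \ref{large} is that the one-dimensional proof \cite{AS} factorizes an extremal polynomial and moves its zeros, and this has no counterpart in several variables. We restrict $F=|f|^2$ to the lines through its maximum and compare, on each line, the integral of $\min(F,\tau)-\delta F$ with its value for Slepian's function. Here $\delta$ is the fraction of energy which that function leaves outside $B_R$, and $\tau$ is its squared value on the boundary. However, $\delta/\tau$ is of order $R^{d/2-1}$. For $d\ge3$ the integrand is therefore negative near the maximum, and a long plateau on a single line destroys the comparison. We exclude plateaus by proving a Gaussian majorant for $F$, using a Remez inequality of sharp order on the lines through two different points.

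Theorem \ref{large} can be read as an uncertainty principle. If $|E|=|B_R|$, $R\ge R_d$ and $\widehat f$ is supported in $B_1$, then
\[
\int_{\R^d\setminus E}|f|^2\ge\delta(R)\int_{\R^d}|f|^2,
\]
where $1-\delta(R)$ is the eigenvalue $\lambda_0([0,R],[0,1])$ of \cite{AB} for $\alpha=d/2-1$. The constant $\delta(R)$ is best possible, and it is of order $R^{d/2}e^{-2R}$. Jaming's extension \cite{J07} of Nazarov's theorem \cite{N} gives a constant of the form $ce^{-CR}$.

The published results that we know for $d\ge2$ do not identify optimal sets. They include a rearrangement inequality which loses a dimensional constant \cite{J11} and bounds of large sieve type \cite{HL}. On the line, optimal sets and stability are also studied in \cite{NRT,Z}. These papers, like \cite{DS93,AS}, take the spectrum to be an interval, so Theorem \ref{small} seems to be new even for $d=1$. The analogous problem for the Gaussian short-time Fourier transform was solved by Nicola and Tilli \cite{NT}.

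Several of our ingredients come from elsewhere. The passage from a ball to a line with weight $|t|^{d-1}$ is familiar from the work of Holt and Vaaler \cite{HV}. The variation in Lemma \ref{variation} changes a single critical value; this is a standard device in Chebyshev and Remez problems (see \cite{TY}). A variational argument was also used in \cite{AS} to show that a level set is connected. Lemma \ref{sumset} is a rough form of an idea of Ruzsa \cite{Ru}.

Section 2 gathers what we need about entire functions. Section 3 contains the estimates for the eigenvalue problem on a ball. The central step is the extremal problem on a line, solved in Section 4. Section 5 connects arbitrary sets with these two problems, and the theorems are deduced in Section 6.

\section{Functions of exponential type and prolate functions}

The positive constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$ unless otherwise stated. Up to the end of Section 5.1 we assume $d\ge2$, and we put $w(t)=|t|^{d-1}$.

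Let $\mathcal H$ be the space of entire functions $h$ of exponential type at most $1$ with $\|h\|<\infty$, where
\[
\|h\|^2=\int_\R|h|^2w,\qquad \|h\|_\rho^2=\int_{|t|>\rho}|h|^2w .
\]
Let $\mathcal P$ be the set of entire functions of type at most $2$ which are nonnegative and integrable on $\R$, and let $\mathcal P_w=\{F\in\mathcal P:\int Fw<\infty\}$.

The following facts can be found in \cite{B}. Every $F\in\mathcal P$ equals $|f|^2$ on $\R$, for some entire $f$ of type at most $1$. Moreover, $\sup_\R F\lesssim\int F$, $|F(z)|\le e^{2|\operatorname{Im}z|}\sup_\R F$, and $|F'|\le2\sup_\R F$ on $\R$. In particular, bounded subsets of $\mathcal P$ are normal families. Since $F$ and $f$ are reproduced by convolution with a fixed Schwartz function, we also have
\begin{equation}\label{bern}
\sup_\R |F''|w+\sup_\R Fw+\|f'\|^2\lesssim\int_\R F(1+w),
\end{equation}
and $Fw\to0$ at infinity if $F\in\mathcal P_w$. Finally, the Logvinenko--Sereda theorem \cite{Ko} implies that
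\begin{equation}\label{LS}
\int_\R F\le C(a)\int_{\R\setminus X}F\qquad\text{for }F\in\mathcal P,\ |X|\le a .
\end{equation}

\begin{lemma}\label{cauchy}
Let $h\in L^2(\R)$ be entire of type at most $1$, let $\rho>0$ and put $\Gamma=\R\setminus(-\rho,\rho)$. For $z\in\mathbb C\setminus\Gamma$,
\[
|h(z)|^2\lesssim\frac{\exp\big(2\re\sqrt{\rho^2-z^2}\big)}{\operatorname{dist}(z,\Gamma)}\int_\Gamma|h|^2 .
\]
\end{lemma}

\begin{proof}
The function $\Phi(z)=h(z)\exp(-\sqrt{\rho^2-z^2})$ is analytic off $\Gamma$. Since $\re\sqrt{\rho^2-z^2}\ge|\operatorname{Im}z|$, the Paley--Wiener theorem shows that $\Phi$ is bounded and tends to zero at infinity. Its boundary values $\Phi_\pm$ on $\Gamma$ have modulus $|h|$. Now apply the Cauchy--Schwarz inequality to
\[
\Phi(z)=\frac1{2\pi i}\int_\Gamma\frac{\Phi_+(t)-\Phi_-(t)}{t-z}\,dt .\qedhere
\]
\end{proof}

Suppose that $F\in\mathcal P$ and that $X$ is an interval of length $2\rho$ containing $(-\frac14,\frac14)$. Then
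\begin{equation}\label{tail}
\int_{\R\setminus X}F\gtrsim\rho e^{-2\rho}F(0).
\end{equation}
Indeed, the factor in Lemma \ref{cauchy} is at most $2e^{2\rho}/\rho$ if the origin is within $\rho/2$ of the centre of $X$, and at most $4e^{\sqrt3\rho}$ otherwise.

The even elements $h$ of $\mathcal H$ correspond to the radial functions $h(|x|)$ in $L^2(\R^d)$ with spectrum in $B_1$. Equivalently, the Hankel transform of order $d/2-1$ of $t^{(d-1)/2}h(t)$ is supported in $[0,1]$. Put
\[
\delta(\rho)=\min\big\{\|h\|_\rho^2/\|h\|^2:\ 0\ne h\in\mathcal H\text{ even}\big\}.
\]
By \cite{S}, the minimizers are the multiples of a single real function $g_\rho$ with $g_\rho(0)=1$. The function $\phi(s)=g_\rho(\rho s)$ is positive on $[0,1]$ and satisfies
\begin{equation}\label{ode}
(P\phi')'=(\rho^2s^2-\chi)\,w\phi,\qquad P(s)=s^{d-1}(1-s^2),
\end{equation}
for some $\chi=\chi(\rho)>0$. It depends smoothly on $(\rho,s)$, because it belongs to a simple eigenvalue of an integral operator with analytic kernel. We write
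\[
I(\rho)=\|g_\rho\|^2,\qquad\tau(\rho)=g_\rho(\rho)^2 .
\]
Varying the function and the radius in the definition of $\delta$ gives
\begin{equation}\label{euler}
\int_{|t|>\rho}hg_\rho w=\delta(\rho)\int_\R hg_\rho w,\qquad \delta'(\rho)I(\rho)=-2\rho^{d-1}\tau(\rho).
\end{equation}
The first identity holds for every $h\in\mathcal H$, since both sides vanish when $h$ is odd.

\section{The eigenvalue problem}

In this section $\rho$ is large. Put
\[
\gamma=\rho^{-d}e^{2\rho},\qquad\beta(h)=\gamma^{1/2}\|h\|_\rho,\qquad e_\rho(z)=\exp\big(\sqrt{\rho^2-z^2}-\rho\big).
\]
For $h\in\mathcal H$, Lemma \ref{cauchy} gives $|h/e_\rho|\lesssim\beta(h)$ on $|z|\le\rho/2$. By Cauchy's estimates,
\begin{equation}\label{amp}
|(h/e_\rho)^{(k)}(z)|\lesssim\beta(h)\rho^{-k}\qquad(|z|\le\rho/4,\ k=0,1,2).
\end{equation}
For real $t$ with $\rho/2\le|t|\le\rho$, Lemma \ref{cauchy} with $\rho+1$ in place of $\rho$ gives $|h(t)|^2\lesssim\rho e^{-(2-\sqrt3)\rho}\beta(h)^2$. Since $2-\sqrt3>1/4$ and $e_\rho(t)\le e^{-t^2/(2\rho)}$, we obtain, for $-\rho\le t\le\rho$,
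\begin{equation}\label{gauss}
|h(t)|\lesssim\beta(h)e^{-t^2/(8\rho)},\qquad
|h(t)|\lesssim\beta(h)\frac{|t|}{\rho}e^{-t^2/(8\rho)}\ \text{ if }h(0)=0.
\end{equation}
The second bound is the first one applied to $h(t)/t$. By integration,
\begin{equation}\label{norms}
\|h\|^2\lesssim\rho^{d/2}\beta(h)^2,\qquad\|h\|^2\lesssim\rho^{d/2-1}\beta(h)^2\ \text{ if }h(0)=0.
\end{equation}

\subsection{Estimation of $\delta$}

The order of $\delta$ agrees with the asymptotic formula in \cite{S}.

\begin{lemma}\label{delta}
We have $\delta(\rho)\asymp\rho^{d/2}e^{-2\rho}$, $I(\rho)\asymp\rho^{d/2}$ and $\beta(g_\rho)\asymp1$.
\end{lemma}

\begin{proof}
Fix a smooth probability density $\eta$ supported in $(0,1)$, and let $u$ be the multiple of
\[
\int_0^1\eta(s)\cos\Big((1-s/\rho)\sqrt{t^2-\rho^2}\Big)ds
\]
with $u(0)=1$. The integral is an even entire function of type at most $1$. It is $O((\rho/|t|)^d)$ for $|t|\ge\rho$, by the decay of $\widehat\eta$, and it is $\asymp e^\rho$ for $|t|\le\sqrt\rho$. Hence $\beta(u)\lesssim1$ and $\|u\|^2\asymp\rho^{d/2}$. Together with (\ref{norms}), this gives $\gamma\delta(\rho)\asymp\rho^{-d/2}$, which is the first assertion.

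It follows that $I(\rho)\asymp\rho^{d/2}\beta(g_\rho)^2$. By (\ref{gauss}), $\beta(g_\rho)\gtrsim1$. The second part of (\ref{norms}), applied to $g_\rho-u$, gives $I(\rho)\lesssim\rho^{d/2}+\rho^{d/2-1}\beta(g_\rho)^2$. Therefore $\beta(g_\rho)\lesssim1$.
\end{proof}

\subsection{Estimation of $\tau$}

\begin{lemma}\label{tau}
We have
\[
\tau'(\rho)\le-c\,\tau(\rho),\qquad I'(\rho)\le\frac d\rho I(\rho),\qquad\tau(\rho)\asymp\rho e^{-2\rho},\qquad-\delta'(\rho)\asymp\delta(\rho).
\]
\end{lemma}

\begin{proof}
Let $q=\partial_\rho\log\phi$, so that $q(0)=0$. Differentiating (\ref{ode}) in $\rho$ gives $(P\phi^2q')'=(2\rho s^2-\chi'(\rho))w\phi^2$. Since $P$ vanishes at $0$ and $1$,
\begin{equation}\label{q}
P(s)\phi(s)^2q'(s)=-2\rho\int_s^1(y^2-A)\,w\phi^2\,dy,\qquad A=\frac{\int_0^1y^2w\phi^2}{\int_0^1w\phi^2}.
\end{equation}
The integrand has mean zero on $[0,1]$ and changes sign once, from negative to positive. Thus $q'\le0$ and $q\le0$. Since $I=2\rho^d(1-\delta)^{-1}\int_0^1w\phi^2$ and $\delta$ decreases, the second assertion follows.

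By (\ref{ode}), the function $Y=-P\phi'/\phi$ satisfies $Y'\ge Y^2-\rho^2$. If $Y(s)\ge2\rho$ for some $s\le3/4$, then $Y$ would blow up before $s+1/\rho$, which is impossible. Hence $\phi'\ge-C\rho\phi$ on $[\frac12,\frac34]$. Consequently, $\phi(y)\gtrsim\phi(s)$ for $\frac12\le s\le\frac23$ and $s\le y\le s+1/\rho$. Also $A\lesssim1/\rho$, by (\ref{gauss}) and Lemma \ref{delta}. So (\ref{q}) gives $q'\le-c$ on $[\frac12,\frac23]$. As $\tau'/\tau=2q(1)$, the first assertion is proved.

By (\ref{euler}), $-\delta'(\rho)\asymp\rho^{d/2-1}\tau(\rho)$. Integrating over $[\rho,\infty)$ and over $[\rho-1,\rho]$, and using the first assertion, we find $\delta(\rho)\lesssim\rho^{d/2-1}\tau(\rho)\lesssim\delta(\rho-1)$. Lemma \ref{delta} now gives the last two assertions.
\end{proof}

\section{An extremal problem on a line}

Let $R$ be large. When no argument is displayed, $\delta$ and $\tau$ stand for $\delta(R)$ and $\tau(R)$. Thus
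\begin{equation}\label{ratio}
\tau\asymp Re^{-2R},\qquad\delta/\tau\asymp R^{d/2-1}.
\end{equation}
Given $C_0\ge1$ and $0<c_0\le1$, define
\begin{equation}\label{theta}
\theta(t)=C_0\exp\big(-c_0\min(|t|,R)^2/R\big)
\end{equation}
and
\[
J(F)=\int_\R\big[\min(F,\tau)-\delta\min(F,\theta)\big]w\,dt .
\]

\begin{proposition}\label{line}
Let $R$ be large enough, depending on $d,C_0,c_0$. If $F\in\mathcal P_w$, $F(0)=1$ and $F'(0)=0$, then
\[
J(F)\ge\frac2d\,\tau R^d .
\]
If equality holds, then $F=g_R^2$ and $\{F>\tau\}=(-R,R)$.
\end{proposition}

\subsection{Preparatory lemmas}

We need a variation which respects the constraints at the origin, a Remez inequality, and the case where $\{F>\tau\}$ is an interval.

\begin{lemma}\label{variation}
Let $F\in\mathcal P$ with $F(0)=1$, and let $x\ne0$ be real with $F'(x)=0$ and $F(x)>0$. There are functions $F_\varepsilon\in\mathcal P$, $\varepsilon\in\R$, such that $F_\varepsilon(0)=1$ and
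\[
F_\varepsilon(t)=F(t)+\varepsilon\frac{tF'(t)}{t-x}+O(\varepsilon^2)\quad\text{in }L^1(\R).
\]
If $F\in\mathcal P_w$ and $F'(0)=0$, then the same is true of $F_\varepsilon$, and the expansion holds in $L^1(w\,dt)$. The implicit constant may depend on $F$ and $x$.
\end{lemma}

\begin{proof}
Write $F=|f|^2$. The function $H=tF'/(t-x)$ is entire of type at most $2$. Since $F(x)>0$, there is a constant $a$ such that $H^2\le aF\,(F+|f'|^2)$ on $\R$. Put $H_2(t)=a\sum_\pm(F+|f'|^2)(\pm t)$. This is an even element of $\mathcal P$, and of $\mathcal P_w$ if $F\in\mathcal P_w$. The functions
\[
F_\varepsilon=\frac{F+\varepsilon H+\varepsilon^2H_2}{1+\varepsilon^2H_2(0)}
\]
have the stated properties.
\end{proof}

\begin{lemma}\label{remez}
Let $F\in\mathcal P$, $\eta>0$ and $L\ge1$. If $\max_\R F\ge\eta e^L$, then
\[
\int_\R\min(F/\eta,1)\,dt\ge L+\log L-C .
\]
\end{lemma}

\begin{proof}
After translating and rescaling $F$, it suffices to treat $\eta=e^{-L}$ and $F(0)=1$. By (\ref{LS}), a minimizing sequence for the integral is bounded in $L^1$. By normality and Fatou's lemma there is a minimizer $F$. Put $U=\min(F/\eta,1)$.

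Suppose that $x\ne0$ is a real critical point with $F(x)>\eta$. Lemma \ref{variation} and dominated convergence give $\int U'(t)\frac{t}{t-x}dt=0$. But $U=1$ near $x$, so integration by parts gives
\[
\int_\R U'(t)\frac{t}{t-x}\,dt=x\int_\R\frac{U(t)-1}{(t-x)^2}\,dt\ne0 .
\]
Thus there is no such point. It follows that $X=\{F>\eta\}$ is an interval and that $\max F=F(0)=1$. Since $|F'|\le2$, this interval contains $(-\frac14,\frac14)$. If $2\rho$ is its length, (\ref{tail}) gives
\[
\int_\R U\ge2\rho+c\rho e^{L-2\rho}.
\]
If $2\rho\le L/2$, the last term is $\gtrsim e^{L/2}$, which suffices. Otherwise it is at least $\frac c4Le^{L-2\rho}\ge\log\frac c4+\log L+L-2\rho$.
\end{proof}

The term $\log L$ cancels the factor $R$ in (\ref{ratio}). Hence, for $F\in\mathcal P$,
\begin{equation}\label{chord}
\max_\R F\ge y\ge e^{-R}\quad\Longrightarrow\quad\int_\R\min(F/\tau,1)\,dt\ge2R+\log y-C .
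\end{equation}
We will combine this with the following identity, where $\chi_R$ is the characteristic function of $[-R,R]$ and $0\le U\le1$:
\begin{equation}\label{bath}
\int_\R|U-\chi_R|\,|w-R^{d-1}|=\Big(\int_\R Uw-\frac2dR^d\Big)-R^{d-1}\Big(\int_\R U-2R\Big).
\end{equation}

\begin{lemma}\label{interval}
Let $M>0$ and let $R$ be large, depending on $d$ and $M$. Let $X=(t_0-\rho,t_0+\rho)$, with $|\rho-R|\le M$ and $|t_0|\le M\sqrt R$. If $F\in\mathcal P_w$, $F(0)=1$ and $F'(0)=0$, then
\begin{equation}\label{int}
\tau\int_Xw+\int_{\R\setminus X}Fw-\delta\int_\R Fw\ge\frac2d\,\tau R^d .
\end{equation}
Equality implies that $F=g_R^2$ and $X=(-R,R)$.
\end{lemma}

\begin{proof}
Constants may depend on $M$. Write $F=|f|^2$ with $f\in\mathcal H$ and $f(0)=1$, so that $\re f'(0)=0$. With $g=g_\rho$, decompose
\[
f(t_0+s)=ag(s)+h(s),\qquad h(0)=0,
\]
and put $\beta=\beta(h)$.

\emph{Step 1. The constraints at the origin.} For $|s|\le M\sqrt R$, (\ref{amp}) and the evenness of $g$ give
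\[
g(s)\asymp1,\quad|g(s)-1|\lesssim\frac{s^2}\rho,\quad|g'(s)|\asymp\frac{|s|}\rho,\quad|h(s)|\lesssim\frac{\beta|s|}\rho,\quad|h'(s)|\lesssim\frac\beta\rho .
\]
The two constraints say that $ag(t_0)=1-h(-t_0)$ and
\[
\frac{g'(t_0)}{g(t_0)}\big(1-\re h(-t_0)\big)=\re h'(-t_0).
\]
Since $t_0^2\lesssim\rho$, they imply
\begin{equation}\label{shift}
|t_0|\lesssim\beta,\qquad|a-1|\lesssim\beta|t_0|/\rho,\qquad\big||a|^2-1\big|\lesssim\beta^2/\rho .
\end{equation}

\emph{Step 2. The quadratic form.} The last two terms on the left of (\ref{int}) equal $Q(ag+h,ag+h)$, where
\[
Q(h_1,h_2)=\int_{|s|>\rho}h_1\overline{h_2}\,w(s+t_0)\,ds-\delta\int_\R h_1\overline{h_2}\,w(s+t_0)\,ds .
\]
We have $w(s+t_0)-w(s)=O(|t_0|(|s|+|t_0|)^{d-2})$. In $Q(g,g)$ only the even part of this difference matters. That part is $O(t_0^2(|s|+|t_0|)^{d-3})$ if $d\ge3$, and it equals $(|t_0|-|s|)_+$ if $d=2$. Moreover, $\gamma\delta\asymp\rho^{-d/2}$ and $|\delta(\rho)-\delta|\lesssim|\rho-R|\delta$. We use (\ref{euler}) and (\ref{norms}) for the terms with weight $w(s)$. For the differences we use (\ref{gauss}) on $|s|\le\rho$ and the Cauchy--Schwarz inequality on $|s|>\rho$. This gives
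\begin{align*}
\gamma Q(g,g)&=\gamma(\delta(\rho)-\delta)I(\rho)+O(t_0^2/\rho),\\
\gamma Q(h,g)&=O\big(\beta|\rho-R|\rho^{-1/2}+\beta|t_0|/\rho\big),\\
\gamma Q(h,h)&=\beta^2\big(1+O(\rho^{-1/2})\big).
\end{align*}
Also $\int_Xw\ge2\rho^d/d$. By (\ref{shift}), the left side of (\ref{int}) minus the right side is therefore at least
\begin{equation}\label{deficit}
\Theta(\rho)+\gamma^{-1}\Big[\beta^2-C\rho^{-1/2}\big(\beta^2+(\rho-R)^2\big)\Big],
\end{equation}
where $\Theta(\rho)=(\delta(\rho)-\delta)I(\rho)+\frac2d\tau\cdot(\rho^d-R^d)$.

\emph{Step 3. The radius.} We have $\Theta(R)=0$ and, by (\ref{euler}),
\[
\Theta'(\rho)=2\rho^{d-1}\big(\tau(R)-\tau(\rho)\big)+\big(\delta(\rho)-\delta(R)\big)I'(\rho).
\]
For $0<|\rho-R|\le M$, Lemmas \ref{delta} and \ref{tau} give $\Theta'(\rho)/(\rho-R)\ge(c-C/R)R^de^{-2R}$. Hence $\Theta(\rho)\gtrsim\gamma^{-1}(\rho-R)^2$, and (\ref{deficit}) is $\gtrsim\gamma^{-1}(\beta^2+(\rho-R)^2)$. This proves (\ref{int}). Equality forces $\rho=R$ and $h=0$. Then $t_0=0$ and $a=1$, by (\ref{shift}).
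\end{proof}

\subsection{Proof of Proposition \ref{line}}

Constants may now depend on $C_0$ and $c_0$. Call $F$ \emph{admissible} if it satisfies the hypotheses of the proposition.

\emph{Step 1. Compactness.} Let $F$ be admissible with $J(F)\le\frac2d\tau R^d$, and put $U=\min(F/\tau,1)$. Since $\theta\ge\tau$, we have $\min(F,\theta)\le\theta U$. By (\ref{ratio}), $\delta\theta(t)\le\tau/R$ for $|t|\ge R$, and $\delta\int_{-R}^R\theta w\lesssim\tau R^{d-1}$. Therefore
\begin{equation}\label{Uw}
\int_\R Uw\le\frac2dR^d+CR^{d-1}.
\end{equation}
Now (\ref{bath}) and (\ref{chord}) give
\begin{equation}\label{U}
\int_\R U\le2R+C,\qquad\max_\R F\lesssim1,\qquad\int_\R|U-\chi_R|\,|w-R^{d-1}|\lesssim R^{d-1}.
\end{equation}
The last estimate implies
\begin{equation}\label{close}
\int_{-R/2}^{R/2}(1-U)\lesssim1,\qquad\int_\R|U-\chi_R|\,|t|^{d-2}dt\lesssim R^{d-3/2};
\end{equation}
for the second bound, treat $||t|-R|\le\sqrt R$ separately. Also $F\lesssim U$, so $\int F(1+w)\lesssim R^d$.

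The integrand of $J$ is nonnegative for $|t|\ge R$ and bounded below elsewhere. Normality and Fatou's lemma show that, if there is any $F$ as above, then $J$ attains its minimum on the admissible functions. So it suffices to consider a minimizer $F$ with $J(F)\le\frac2d\tau R^d$, and to prove that $J(F)=\frac2d\tau R^d$, $F=g_R^2$ and $\{F>\tau\}=(-R,R)$.

\emph{Step 2. The origin lies deep inside $X=\{F>\tau\}$.} Suppose that $F(z)=0$ with $|z|\le R/4$. Real zeros of $F$ are multiple, so
\[
F_1(t)=\frac{R^2}{16}\,\frac{F(t)}{(t-z)(t-\bar z)}
\]
belongs to $\mathcal P$. We have $F_1\le F$ for $|t|\ge R/2$. By (\ref{U}) and (\ref{close}), $\int\min(F_1/\tau,1)\le2R+C$. Then (\ref{chord}) gives $F_1(0)\lesssim1$, that is, $|z|\gtrsim R$.

Thus $F$ has no zeros in a disc $|z|\le2\epsilon R$, for a constant $0<\epsilon\le1/8$. In this disc $\log|F|\le4\epsilon R+C$. The Borel--Carath\'eodory inequality gives $|\log F|\le R+C$ on $|z|\le\epsilon R$. By (\ref{ratio}), $[-\epsilon R,\epsilon R]\subset X$.

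\emph{Step 3. The set $X$ is an interval.} Otherwise a second component of $X$ contains a critical point $x$ of $F$. By symmetry we may assume that $x\ge\epsilon R$. Put $u(t)=tw(t)/(t-x)$. The sets $\{F=\tau\}$ and $\{F=\theta\}$ are null, by analyticity. Hence Lemma \ref{variation} and the minimality of $F$ give
\begin{equation}\label{critical}
\int_\R U'u\,dt=\frac\delta\tau\int_{\{F<\theta\}}F'u\,dt .
\end{equation}
We will show that the two sides have different orders of magnitude.

Write $F=|f|^2$, so that $|F'|\le2\sqrt F|f'|$ and $|f'|\lesssim1$. We split the integral on the right into three parts.
\begin{itemize}
\item On $|t|\le\epsilon R/2$ the integrand is $O(\sqrt\theta\,|t|^d/R)$. This part is $O(R^{(d-1)/2})$.
\item On $|t-x|\le R^{-2d}$ the integrand is $O(xR^d)$, by (\ref{bern}) and $F'(x)=0$. This part is $O(xR^{-d})$.
\item On the rest of $\{F<\theta\}$ we have $|u|\lesssim xR^{2d}w$ and $F\le\theta U\lesssim e^{-cR}U$. By the Cauchy--Schwarz inequality, (\ref{bern}) and (\ref{Uw}), this part is also $O(xR^{-d})$.
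\end{itemize}
By (\ref{ratio}), the right side of (\ref{critical}) is $O(R^{d-3/2}+x/R)$.

For the left side, let $t_*=\frac{d}{d-1}x$. Then $u'\le0$ on $(0,x)\cup(x,t_*)$, while $|u'|\lesssim|t|^{d-2}$ outside $[0,t_*]$. Since $U=1$ near $x$, integration by parts gives
\[
-\int_\R U'u=u(t_*)+\int_0^{t_*}(U-1)u'+\int_{\R\setminus[0,t_*]}Uu' .
\]
The middle term is nonnegative. In the last term we replace $U$ by $\chi_R$, using (\ref{close}). With $b=\max(t_*,R)$, we find
\begin{align*}
-\int_\R U'u&\ge u(b)-u(-R)-CR^{d-3/2}\\
&\ge b^{d-1}-\frac{R^{d-1}}{1+\epsilon}-CR^{d-3/2}\gtrsim b^{d-1}.
\end{align*}
Since $b\ge\max(x,R)$, this contradicts (\ref{critical}) for large $R$.

\emph{Step 4. The position of $X$.} We now know that $X=(t_0-\rho,t_0+\rho)\supset[-\epsilon R,\epsilon R]$. By (\ref{U}), (\ref{tail}) and (\ref{ratio}),
\[
2R+C\ge\int_\R U\ge2\rho+ce^{2(R-\rho)},
\]
so $|\rho-R|\lesssim1$. Next, $\int_Xw\ge\frac2d\rho^d+(d-1)t_0^2\rho^{d-2}$, and (\ref{Uw}) gives $t_0^2\lesssim R$. Thus Lemma \ref{interval} applies. Since $J(F)$ is at least the left side of (\ref{int}), the proposition follows.\qed

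\section{Arbitrary sets and the eigenvalue problem}

Here we show that sets which concentrate at least as well as balls must have a special structure.

\subsection{Large sets}

Let $\mathcal P(\R^d)$ be the set of nonzero, nonnegative, continuous, integrable functions on $\R^d$ whose Fourier transform vanishes outside $B_2$. Such a function $F$ is smooth and tends to zero at infinity. For every $x\in\R^d$ and almost every unit vector $\omega$, the function $t\mapsto F(x+t\omega)$ belongs to $\mathcal P_w$, because
\begin{equation}\label{polar}
\int_{\R^d}F=\frac12\int_{\mathbb S^{d-1}}\int_\R F(x+t\omega)\,w(t)\,dt\,d\omega .
\end{equation}

\begin{lemma}\label{majorant}
There are $C_0\ge1$ and $0<c_0\le1$, depending only on $d$, such that the following holds for large $R$. Let $F\in\mathcal P(\R^d)$ satisfy $\max F=F(0)=1$, and suppose that
\begin{equation}\label{better}
\int_{\R^d\setminus E}F\le\delta\int_{\R^d}F
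\end{equation}
for some set $E$ with $|E|=|B_R|$. Then $F(x)\le\theta(|x|)$ for all $x$, with $\theta$ as in (\ref{theta}).
\end{lemma}

\begin{proof}
Put $N=\max(e,R^{-d/2}\int F)$. Since $\int F\le2\int_EF\le2|E|$, we have $N\lesssim R^{d/2}$. Let $U=\min(F/(N\tau),1)$. By (\ref{better}) and (\ref{ratio}),
\[
\int_{\R^d}U\le|E|+\frac{\delta}{N\tau}\int_{\R^d}F\le|B_R|+CR^{d-1}.
\]
Let $x$ be a point with $F(x)\ge Ne^{-R}$, and put $\Delta=\log(N/F(x))$, so that $1\le\Delta\le R$. By (\ref{chord}), the integral of $U$ over almost every line through $x$ is at least $2R-C\Delta$. We apply (\ref{bath}) on each of these lines and integrate over the directions. This gives
\[
\int_{\R^d}|U(z)-\chi_{x+B_R}(z)|\,\Big|1-\frac{R^{d-1}}{|z-x|^{d-1}}\Big|\,dz\lesssim R^{d-1}\Delta .
\]
Outside the shell $||z-x|-R|\le\sqrt{R\Delta}$, the second factor is $\gtrsim\sqrt{\Delta/R}$. Hence
\[
\int_{\R^d}|U-\chi_{x+B_R}|\lesssim R^{d-1}\sqrt{R\Delta}.
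\]
The same bound holds with $0$ in place of $x$, since $F(0)\ge F(x)$. But the symmetric difference of $B_R$ and $x+B_R$ has measure $\gtrsim R^{d-1}\min(|x|,R)$. Therefore $\min(|x|,R)^2\lesssim R\Delta$, that is,
\[
F(x)\le N\exp\big(-c_0\min(|x|,R)^2/R\big).
\]
Taking $c_0\le1$, this also holds where $F(x)<Ne^{-R}$. Finally,
\[
\frac12\int_{\R^d}F\le\int_EF\le\int_{\R^d}\min\big(1,Ne^{-c_0|x|^2/R}\big)dx+N|E|e^{-c_0R}\lesssim(R\log N)^{d/2}.
\]
Thus $N\lesssim(\log N)^{d/2}$, and $N$ is bounded by a constant $C_0$.
\end{proof}

\subsection{Small sets}

In this subsection $d\ge1$ and $R$ is small. For a set $E$ with $|E|=|B_1|$, let $\mu_E$ be the normalized Lebesgue measure on $E$. For two such sets, let $\sigma(E,S)$ be the norm of the operator
\[
K:L^2(\mu_S)\to L^2(\mu_E),\qquad Kf(x)=\int e^{iRx\cdot\xi}f(\xi)\,d\mu_S(\xi).
\]
Then
\begin{equation}\label{sigma}
\lambda_0(RE,S)=(2\pi)^{-d}|B_1|^2R^d\,\sigma(E,S)^2 .
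\end{equation}
The quantity $\sigma(E,S)$ is symmetric and at most $1$. It is unchanged if either set is translated, or if $(E,S)$ is replaced by $(TE,(T^\top)^{-1}S)$ with $|\det T|=1$. Pairs related by these last operations will be called \emph{equivalent}. Put $\sigma_0=\sigma(B_1,B_1)$. Testing on constants gives $\sigma_0\ge\cos R$.

\begin{lemma}\label{sumset}
Let $A\subset\R^d$ be compact, with $0\in A$ and $|A|>0$. There is an invertible matrix $T$ such that $A\subset T[-1,1]^d$ and, for every integer $j\ge1$, the sum of $(d+1)j$ copies of $A$ has measure at least $j^d\min(|\det T|,\,2^{-d}j|A|)$.
\end{lemma}

\begin{proof}
Choose the columns of $T$ in $A$ so as to maximize $|\det T|$. After a linear change of variables, $T$ is the identity. Then $A\subset[-1,1]^d$ by Cramer's rule, so the image of $A$ in $\R^d/\mathbb Z^d$ has measure at least $2^{-d}|A|$. Kneser's theorem \cite{Kn} says that $|X+Y|\ge\min(1,|X|+|Y|)$ for nonempty compact subsets of this torus. Hence the image of the sum $A_j$ of $j$ copies of $A$ has measure at least $\min(1,2^{-d}j|A|)$. The sum of $(d+1)j$ copies contains $A_j+\{0,\dots,j\}^d$, which covers this image at least $j^d$ times.
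\end{proof}

For $h\in L^2(\R^d)$, a set of measure $|B_1|$ which maximizes the integral of $|h|^2$ will be called a \emph{best set} for $h$.

\begin{lemma}\label{bounded}
Let $R$ be small and $\sigma(E,S)\ge\sigma_0$. Let $f$ be a unit vector at which $K$ attains its norm, regard $Kf$ as a function on $\R^d$, and let $E'$ be a best set for it. Obtain $S'$ in the same way from the pair $(S,E')$. Then
\begin{equation}\label{chain}
\sigma(E,S)\le\sigma(E',S)\le\sigma(E',S'),
\end{equation}
and $(E',S')$ is equivalent to a pair of subsets of $B_C$.
\end{lemma}

\begin{proof}
The inequalities (\ref{chain}) follow from the construction. Put
\[
q(x)=\min_{|\zeta|=1}\|e^{iRx\cdot\xi}-\zeta\bar f\|_{L^2(\mu_S)}=\sqrt{2-2|Kf(x)|},
\]
and define $p(x)$ in the same way with $1$ in place of $f$. By the triangle inequality, $p$ is subadditive and
\[
p(x-y)\le q(x)+q(y),\qquad q(x+y)\le q(x)+p(y).
\]
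By Plancherel's theorem, $|\{p\le1\}|\lesssim R^{-d}$.

We have $\int q^2d\mu_E\le2(1-\sigma_0^2)\le2R^2$. So the compact set $A_0=\{q\le2R\}$ has measure at least $|B_1|/2$. The compact set $A=\{q\le6R\}$ contains $A_0+A_0-A_0$, so $|A|\ge|B_1|$ by the Brunn--Minkowski inequality. Hence $E'\subset A$.

Fix $x_0\in A$. Then $p\le12R$ on $A-x_0$. We apply Lemma \ref{sumset} to this set, with $j=\lfloor1/(12(d+1)R)\rfloor$. The sumset lies in $\{p\le1\}$, so $\min(|\det T|,2^{-d}j|B_1|)\lesssim1$. For small $R$ this means that $|\det T|\lesssim1$. After passing to an equivalent pair, $E'\subset B_C$.

Let $p_1$ be defined like $p$, with $\mu_{E'}$ in place of $\mu_S$. The same argument shows that $p_1\le12R$ on $S'-S'$. On the other hand,
\[
p_1(\xi)^2\ge\iint\big(1-\cos(R\,\xi\cdot(x-y))\big)\,d\mu_{E'}(x)\,d\mu_{E'}(y)\gtrsim\min(1,R^2|\xi|^2),
\]
because the one-dimensional marginals of $\mu_{E'}$ have bounded support and bounded density. Hence $S'$ has diameter $O(1)$.
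\end{proof}

\begin{lemma}\label{local}
Let $M>0$ and let $R$ be small, depending on $d$ and $M$. If $E,S\subset B_M$ and $\sigma(E,S)\ge\sigma_0$, then $(E,S)$ is equivalent to $(B_1,B_1)$.
\end{lemma}

\begin{proof}
Constants may depend on $M$. The eigenvalues of the covariance matrix of $\mu_E$ are $\asymp1$. So, after enlarging $M$, we may assume that this matrix is a multiple of the identity and that both sets have their centroid at the origin. Put
\[
\nu_E=\mu_E-\mu_{B_1},\qquad D_E=\int|x|^2d\nu_E=\frac1{|B_1|}\int_{E\triangle B_1}\big||x|^2-1\big|\,dx .
\]
The total variation of $\nu_E$ satisfies $\|\nu_E\|^2\lesssim D_E$. Define $\nu_S$ and $D_S$ likewise.

For the pair $(B_1,B_1)$, the operator $K$ is within $R$ of the projection onto the constants. On radial functions it is self-adjoint, with the positive kernel $\cos(Rx\cdot\xi)$. So there is a radial function $\varphi$, positive on $B_1$, with $\varphi(0)=1$ and
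\begin{equation}\label{varphi}
\sigma_0\varphi(x)=\int e^{iRx\cdot\xi}\varphi(\xi)\,d\mu_{B_1}(\xi)\qquad(x\in\R^d).
\end{equation}
Expanding the exponential, we see that $\varphi=1+O(R^2)$ on $B_M$, and that its derivative with respect to $|x|^2$ there is $-R^2/(2d+4)+O(R^4)$. Therefore
\begin{equation}\label{gain}
\int\varphi^2d(\nu_E+\nu_S)\le-cR^2(D_E+D_S).
\end{equation}

On $L^2(\mu_E)\oplus L^2(\mu_S)$, consider
\[
\mathcal A=\begin{pmatrix}-\sigma_0&K\\K^*&-\sigma_0\end{pmatrix},\qquad v=(\varphi,\varphi).
\]
By (\ref{varphi}), the first component of $\mathcal Av$ is $\int e^{iRx\cdot\xi}\varphi\,d\nu_S$. This is $O(R^2\|\nu_S\|)$, since $\nu_S$ annihilates affine functions. The second component is similar, so
\[
\|\mathcal Av\|^2\lesssim R^4(D_E+D_S).
\]
Again by (\ref{varphi}),
\[
\langle\mathcal Av,v\rangle=\sigma_0\int\varphi^2d(\nu_E+\nu_S)+2\iint\cos(Rx\cdot\xi)\varphi(x)\varphi(\xi)\,d\nu_E(x)\,d\nu_S(\xi).
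\]
The last integrand equals $\varphi(x)+\varphi(\xi)-1-\frac12R^2(x\cdot\xi)^2+O(R^4)$. Our normalization gives $\iint(x\cdot\xi)^2d\nu_Ed\nu_S=D_ED_S/d\ge0$. With (\ref{gain}), this yields
\[
\langle\mathcal Av,v\rangle\le-cR^2(D_E+D_S).
\]

The largest eigenvalue of $\mathcal A$ is $a=\sigma(E,S)-\sigma_0$, and $0\le a\le R^2$. The rest of the spectrum lies below $-1/2$, since $K$ is within $O(R)$ of an operator of rank one. Thus $(\mathcal A-a)(\mathcal A+\frac12)\ge0$, as in Temple's inequality, and
\[
0\le\|\mathcal Av\|^2+\big(\tfrac12-a\big)\langle\mathcal Av,v\rangle\le(CR^4-cR^2)(D_E+D_S).
\]
Hence $D_E=D_S=0$, which means that $E=S=B_1$.
\end{proof}

\section{Proof of the main results}

For large sets we obtain a statement about all nonnegative bandlimited functions, whether or not they are of the form $|f|^2$.

\begin{theorem}[Nonnegative functions]\label{positive}
Let $d\ge2$, let $R\ge R_d$ and $|E|=|B_R|$. For every $F\in\mathcal P(\R^d)$,
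\[
\int_{\R^d\setminus E}F\ge\delta(R)\int_{\R^d}F .
\]
Equality holds if and only if, for some $x_0$, we have $E=x_0+B_R$ and $F$ is a multiple of $g_R(|x-x_0|)^2$.
\end{theorem}

\begin{proof}
The pairs described give equality, by the definition of $g_R$. It remains to show that they are the only pairs satisfying (\ref{better}). We may assume that $\max F=F(0)=1$. By Lemma \ref{majorant}, $F(x)\le\theta(|x|)$. For almost every $\omega$, the function $F_\omega(t)=F(t\omega)$ satisfies the hypotheses of Proposition \ref{line}. Hence, by (\ref{polar}),
\begin{align*}
\tau|B_R|\le\frac12\int_{\mathbb S^{d-1}}J(F_\omega)\,d\omega&=\int_{\R^d}\big[\min(F,\tau)-\delta F\big]\\
&\le\tau|E|+\int_{\R^d\setminus E}F-\delta\int_{\R^d}F\le\tau|E| .
\end{align*}
All three inequalities are thus equalities. The first gives $F(x)=g_R(|x|)^2$ and $\{F>\tau\}=B_R$. The second gives $\{F>\tau\}\subset E$. So $E=B_R$.
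\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
If $f\ne0$ and $\widehat f$ vanishes outside a set $S$ of diameter at most $2$, then $|f|^2\in\mathcal P(\R^d)$. Theorem \ref{positive} gives $\lambda_0(E,S)\le1-\delta(R)$, with equality only if $E$ is a ball. The function $g_R(|x|)$ then shows that $\lambda_0(B_R,B_1)=1-\delta(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
The concentration is unchanged by translations and by $(E,S)\mapsto(TE,(T^\top)^{-1}S)$, for any invertible $T$. By (\ref{sigma}), it therefore suffices to show that a pair with $|E|=|S|=|B_1|$ and $\sigma(E,S)\ge\sigma_0$ is equivalent to $(B_1,B_1)$.

By Lemmas \ref{bounded} and \ref{local}, the pair $(E',S')$ is equivalent to $(B_1,B_1)$. So equality holds throughout (\ref{chain}). In particular, $S$ and $S'$ are best sets for the same function. The squared modulus of this function is real analytic and nonconstant, because $E'$ is bounded. Its level sets are therefore null, and $S=S'$. Now $S$ is bounded, and the same argument gives $E=E'$.
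\end{proof}

We end with a remark on the remaining values of $R$. The proof of Theorem \ref{positive} works for any $R$ for which the conclusions of Lemma \ref{majorant} and Proposition \ref{line} hold with a common majorant $\theta$. We have verified this only for large $R$. We expect (\ref{main1}) to hold for every $R>0$.

\end{document}
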